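\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title[Characters of quantum representations]{Characters of quantum representations of mapping class groups at large level and arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized trace of a non-central mapping class in the Witten--Reshetikhin--Turaev representation tends to zero as the level grows, uniformly over all simple Lie algebras. It follows that the eigenvalues of every class of infinite order equidistribute on the circle, however the rank varies with the level.
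\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g\ge2$, and let $\Mod(\Sigma)$ be its mapping class group. To a complex simple Lie algebra $\g$ and an integer $k\ge1$, called the level, the Witten--Reshetikhin--Turaev theory associates an invariant $Z$ of $3$-manifolds and a projective unitary representation $U$ of $\Mod(\Sigma)$ on a finite dimensional space $\mathcal H$. Set
\[
\Theta_{\g,k}(\phi)=\frac{|\tr U(\phi)|}{\dim\mathcal H}=\frac{|Z(M_\phi)|}{Z(\Sigma\times S^1)},
\]
where $M_\phi$ is the mapping torus of $\phi$. This number lies in $[0,1]$ and equals $1$ exactly when $U(\phi)$ is a scalar. We ask for its limit at large level.

The inequality $\Theta_{\g,k}(\phi)<1$, for non-central $\phi$ and large $k$, is known as asymptotic faithfulness. It was proved by Andersen \cite{A06} for the geometric $SU(n)$ theories, and by Freedman, Walker and Wang \cite{FWW} for $SU(2)$. Bloomquist and Wang \cite{BW} treated the skein theory of $SU(3)$ and conjectured the same for all simple groups; see \cite{B} for $Sp(4)$. Asymptotic expansions of $Z(M_\phi)$ were obtained in \cite{C,AP} for a fixed special unitary group, when the moduli space is smooth and under conditions on the fixed points of $\phi$. Limits of traces of curve operators were found in \cite{MN} for $SU(2)$, see also \cite{BFK,A10}. In all these works the group is fixed.

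Our main result, Theorem~\ref{main}, says that for every non-central $\phi$,
\[
\lim_{k\to\infty}\ \sup_{\g}\ \Theta_{\g,k}(\phi)=0.
\]
No condition on fixed points is needed, and the rank may be comparable to the level or much larger. In that range there is no fixed moduli space to quantize, and to our knowledge even a threshold for faithfulness independent of the rank was not known. We do not obtain a rate of convergence.

The proof compares the curve operators of a curve $\alpha$ and of $\phi(\alpha)$. For fixed $\g$, their joint distribution converges to that of two trace functions on the space of flat connections (Theorem~\ref{fixed}, which extends \cite{MN} to all $\g$). When rank and level both grow, it converges to a product of Gaussians (Theorem~\ref{large}). The latter rests on an estimate for Turaev's shadow state sum and on a count of the objects of small quantum dimension. Related questions about classical flat connections of large rank are studied in \cite{M,D}; the second paper also uses spin networks. Consequences for the operators $U(\phi)$ are collected in section~\ref{sec5}.

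\section{Preliminaries}

We write $\tau$ for the trace divided by the dimension. Consider first a permutation $s$ of a finite set. The normalized trace of its matrix is the proportion of fixed points. It is small as soon as some function $f$ satisfies $f\circ s\ne f$ at most points. The next lemma is the same remark for a unitary operator. The principle that operators moving localized states to different places are almost orthogonal is familiar; see \cite{SUV} for its operator norm version for Fourier integral operators.

\begin{lemma}\label{sep}
Let $U$ be unitary, $A$ self-adjoint, and $B=UAU^{-1}$. Let $P_x$, $Q_y$ be the spectral projections of $A$, $B$. Then $m=\sum\tau(P_xQ_y)\delta_{(x,y)}$ is a probability measure on $\mathbf R^2$ with moments $\tau(A^aB^b)$, and
\[
|\tau(U)|^2\le m(\{x=y\}).
\]
\end{lemma}

\begin{proof}
We have $\tau(P_xQ_y)=\tau(P_xQ_yP_x)\ge0$, which gives the first claim. Set $W=\sum P_xQ_x$. Since $U=\sum Q_xUP_x$, we get $\tau(U)=\tau(UW)$. Also $\tau(W^*W)=\sum\tau(P_xQ_x)$. Now apply the Cauchy--Schwarz inequality.
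\end{proof}

We recall the facts about the theory that we use; see \cite{BK,T}, and \cite{We} for unitarity. Let $r$ be the rank of $\g$, let $\theta$ be the highest root, with $(\theta,\theta)=2$, and let $\rho$ be the Weyl vector. Set $\kappa=k+h^\vee$, where $h^\vee$ is the dual Coxeter number. The theory comes from a unitary modular category built from the quantum group of $\g$, with a parameter $q$ which tends to $1$ as $k\to\infty$. Its simple objects, or colors, form the set $P_k$ of dominant weights $c$ with $(c,\theta)\le k$. Their dimensions are
\begin{equation}\label{weyl}
d_c=\prod_{\xi>0}\frac{\sin \pi t_\xi(c)}{\sin\pi t_\xi(0)}\ge1,\qquad t_\xi(c)=\frac{(c+\rho,\xi)}\kappa\in(0,1),
\end{equation}
where $\xi$ runs over the positive roots. Set $\D=(\sum d_c^2)^{1/2}$. The multiplicity of $c'$ in $c\otimes\lambda$ is at most the classical one, with equality if $c+\lambda\in P_k$. In particular, it is at most the multiplicity of the weight $c'-c$ in the $\g$-module $V_\lambda$.

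Number the nodes of the affine Dynkin diagram by $0,\dots,r$, as in Bourbaki. A color has affine Dynkin labels $a_i\ge0$ with $\sum m_ia_i=k$, where $m_i$ are the comarks. Thus $P_k$ lies in a simplex with vertices $v_i$ and barycentric coordinates $p_i=m_ia_i/k$. A node is \emph{special} if a diagram automorphism takes it to $0$. The vertices at the special nodes are invertible objects. They form a group $\J$, which acts on the labels by diagram automorphisms and is simply transitive on the special nodes.

A colored framed link $L\subset\Sigma\times[0,1]$ defines an operator $T_L$ on $\mathcal H$, with $\tr T_L=Z(\Sigma\times S^1,L)$. Stacking links multiplies the operators. We write $T^X_\alpha$ when $L$ is a simple curve $\alpha\subset\Sigma$ colored by an object $X$. The map $X\mapsto T_\alpha^X$ takes sums, tensor products and duals to sums, products and adjoints, and
\begin{equation}\label{cov}
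U(\phi)T^X_\alpha U(\phi)^{-1}=T^X_{\phi(\alpha)}.
\end{equation}

For a compact subsurface $S\subset\Sigma$, a link in $S\times[0,1]$ can be viewed in $S\times S^1\subset\partial(S\times D^2)$. Set
\[
\langle L\rangle_S=\D^{\chi(S)}Z\big(\partial(S\times D^2),L\big),
\]
with the normalization $Z(S^3)=\D^{-1}$. For a disc, this is the usual evaluation of a ribbon graph. The surgery formula, and gluing along a sphere, give two rules.
\begin{itemize}
\item[(a)] If $S'$ is obtained by attaching a disc along a boundary curve $\gamma$ of $S$, then $\langle L\rangle_{S'}=\sum_cd_c\langle L\cup\gamma^c\rangle_S$. Here $\gamma^c$ has color $c$ and the surface framing. There is no anomaly factor, since $S\times D^2$ and $S'\times D^2$ have signature zero.
\item[(b)] If the strands running along a band of $S$ have tensor product $W$, we may cut the band, close the two ends by $u$ and $u^*$, and sum over an orthonormal basis $u$ of $\Hom(1,W)$.
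\end{itemize}

Represent $L$ by a diagram on $\Sigma$ with the surface framing. Its \emph{edges} are the arcs between crossings and the components without crossings. Its \emph{regions} are the components of the complement of a regular neighborhood. If $R$ is a region with $n_R$ corners, set $\sigma_R=n_R/4-\chi(R)$. Euler's formula gives $\sum\sigma_R=2g-2$. For a function $h$ on the regions, let
\[
E(h)=\sum_R\sigma_Rh_R+\frac14\sum_{\text{crossings}}|h_1-h_2+h_3-h_4|,
\]
where $h_1,\dots,h_4$ are the values around the crossing, in cyclic order. A \emph{state} consists of a color $c_R$ for each region and, for each edge, an element of a fixed orthonormal basis of $\Hom(1,c_R^*\otimes X\otimes c_{R'})$. Here $X$ is the color of the edge and $R$, $R'$ are its sides. Its \emph{height} is the function $h_R=\log d_{c_R}\ge0$.

Remove a disc from one region $R_0$ to get a surface $\Sigma^\circ$ with boundary $\gamma$, and set $t_c(L)=d_c\langle L\cup\gamma^c\rangle_{\Sigma^\circ}$. The expansion in the next proof is the shadow state sum of \cite[Ch.~X]{T}.

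\begin{lemma}\label{sum}
We have
\begin{equation}\label{tau}
\tau(T_L)=\frac{\sum_ct_c(L)}{\sum_cd_c^{2-2g}},\qquad |t_c(L)|\le\sum_{\text{states with }c_{R_0}=c}e^{-E(h)}.
\end{equation}
Moreover, $t_{J\otimes c}(L)=t_c(L)$ for $J\in\J$.
\end{lemma}

\begin{proof}
By (b), a band carrying only two oppositely oriented strands of colors $c$, $c'$ can be removed at the cost of a factor $\delta_{cc'}/d_c$. Hence $t_c(\emptyset)=d_c^{2-2g}$, and the first formula follows from (a).

Cut the regions into discs by disjoint arcs, and take one of the discs in $R_0$ as the removed one. Apply (a) to the other discs, and (b) to the bands along the arcs. This leaves one color per region, with the factor $d_{c_R}^{\chi(R)}$. Now apply (b) along the edges. We get a sum over states, in which each crossing contributes the value of a tetrahedral graph.

Let $c_1,\dots,c_4$ be the colors around a crossing of strands $X$, $Y$. After dualizing strands if needed, the value is, up to a phase, the trace of a composition
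\[
c_3\to c_2\otimes Y\to c_1\otimes X\otimes Y\to c_1\otimes Y\otimes X\to c_4\otimes X\to c_3.
\]
The middle arrow is unitary. A unit invariant vector, viewed as a morphism $c'\to c\otimes X$, is $d_{c'}^{-1/2}$ times an isometry. So the value has modulus at most $(d_{c_2}d_{c_4})^{-1/2}$. Rotating the picture gives the bound $(d_{c_1}d_{c_3})^{-1/2}$ as well. The smaller of the two is
\[
\exp\Big(-\tfrac14(h_1+h_2+h_3+h_4)-\tfrac14|h_1-h_2+h_3-h_4|\Big).
\]
Multiplying over crossings and regions gives $e^{-E(h)}$.

Finally, $\gamma^{J\otimes c}$ is a pair of parallel curves. Moved in the $S^1$ direction, the one colored $J$ bounds a copy of $\Sigma^\circ$ disjoint from the rest of the link. Since $J\otimes J^*=1$ and $d_J=1$, band moves on this curve do not change the invariant. They reduce the surface to a disc, and then the curve can be erased.
\end{proof}

\begin{lemma}\label{coerc}
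Let the diagram consist of two non-isotopic essential simple curves $\alpha$, $\beta$ in minimal position. Then there is $\eps>0$ such that $E(h)\ge\eps\max h$ for all $h\ge0$.
\end{lemma}

\begin{proof}
No region is a disc with fewer than four corners, or an annulus without corners. Hence $\sigma_R\ge0$, with equality only for squares.

We claim that each side of $\alpha$ borders a region which is not a square. Suppose that all regions along one side are squares. Every $\beta$-edge of such a square has an end on that side of $\alpha$, so the region across it belongs to the same family. These squares therefore fill a component of $\Sigma\setminus\alpha$, which then has Euler characteristic zero. This is impossible for $g\ge2$. The same claim holds for $\beta$.

Let $h\ge0$ and $E(h)=0$. Then $h$ vanishes off the squares, and its jump across $\alpha$ is constant along $\alpha$. A nonzero jump would make $h$ positive along one whole side of $\alpha$, contrary to the claim. The same applies to $\beta$. Thus $h$ is constant, and so $h=0$. The lemma follows by homogeneity and compactness.
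\end{proof}

\section{Objects of small dimension}

To use \eqref{tau}, we need to know that few colors have small dimension. For fixed $\g$, this is the estimate behind the passage from Verlinde's formula to Witten's volume formula \cite{Wi}.

\begin{lemma}\label{tight}
Fix $\g$ and $\eta>0$. There is a finite set $F$ of dominant weights such that $\sum_{c\in P_k\setminus\J\otimes F}d_c^{-2}<\eta$ for all large $k$.
\end{lemma}

\begin{proof}
Every color has $p_j\ge1/(r+1)$ for some $j$. Let $N$ be the number of positive roots of $\g$, and let $N_j$ be that number for the affine diagram with the node $j$ removed. Then $N_j\le N$, with equality only for special $j$.

The denominator in \eqref{weyl} is $O(\kappa^{-N})$. In the numerator, we use $\sin\pi t\ge2\min(t,1-t)$. The numbers $\kappa t_\xi$ and $\kappa(1-t_\xi)$ are the values of $c+\rho$, as an affine weight of level $\kappa$, on the affine roots $\xi$ and $\delta-\xi$. Such a value is at least $\kappa/C$ if the root involves the node $j$. For exactly $N_j$ of the $\xi$, one of the two roots does not involve $j$. Its value is then at least $1/C$, and at least $(1+a_i)/C$ if it is the $i$th simple root. Therefore
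\[
d_c\ge C^{-1}\kappa^{N-N_j}\prod_{i\ne j}(1+a_i).
\]
The non-special $j$ contribute $O(\kappa^{-2})$ to the sum. For special $j$, use $\J$ to reduce to $j=0$, and note that $\sum\prod_{i\ne0}(1+a_i)^{-2}$ converges.
\end{proof}

In the rest of this section, $\g$ is classical and $\min(r,k)\to\infty$, so $m_i\in\{1,2\}$. Let $H(c)=\log d_c$. Formula \eqref{weyl} extends $H$ to a concave function on the simplex. We write $Q=o(H)$ if for each $\eta>0$ we have $Q\le\eta H$ once $\min(r,k)$ is large enough, uniformly in the point considered. Set $e(i)=\min(i,r-i)$ in types $B$, $C$, $D$. Set $e(i)=r$ in type $A$, where all nodes are special.

\begin{lemma}\label{vertex}
For non-special $i$, we have $\log k+\log(2+e(i))=o(H(v_i))$.
\end{lemma}

\begin{proof}
Write $[z]=\sin(\pi z/\ell)$. In the standard coordinates $x_j$ of $c+\rho$, the numerator in \eqref{weyl} is $\prod_{j<l}[x_j-x_l][x_j+x_l]\prod_jw(x_j)$, and $\rho_j=r-j+s$, with the following data:
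\[
\begin{array}{c|ccccc}
&\ell&s&w(z)&K&K'\\ \hline
B&k+2r-1&1/2&[z]&k/2&K-1\\
C&2k+2r+2&1&[2z]&k&K+1\\
D&k+2r-2&0&1&k/2&K-1
\end{array}
\]
Let $u_i=(K,\dots,K,0,\dots,0)$, with $i$ entries $K$, and let $H_i=H(u_i)$. For non-special $i$ we have $v_i=u_i$. Also $H_0=0$, and $H_r=0$ in types $C$, $D$.

In type $B$, the product for $u_r$ telescopes to
\[
e^{H_r}=2\prod_{j=0}^{r-1}(2\sin\vartheta_j)^{-1},\qquad\vartheta_j=\pi(j+\tfrac12)/\ell\le\pi/2.
\]
Treating $k\ge0$ as a real variable, we get $\partial_kH_r=\ell^{-1}\sum\vartheta_j\cot\vartheta_j\ge r/(4\ell)$. Hence $H_r\ge\frac r4\log(1+\frac k{2r})$, which settles the case $i=r$.

Let $1\le i<r$ and $x=\rho_i$. The points $u_{i-1}+\rho$, $u_i+\rho$, $u_{i+1}+\rho$ differ only in the coordinates $i$ and $i+1$. Let $P(z)=w(z)\prod_{j\ne i,i+1}[z-x_j][z+x_j]$. The $x_j$ in this product form two progressions with step one, so that
\[
\frac{P(z)}{P(z-1)}=\psi(z)\,\frac{[z+x-2]\,[x+K+1-z]}{[z-x+1]\,[z+x+K]},
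\]
where $\psi=1$ in type $C$ and $\psi=[2z]/[2z-2]$ in types $B$, $D$. With $y=2x+K-1$, we obtain
\begin{align*}
e^{H_{i-1}-2H_i+H_{i+1}}&=\frac{P(x)}{P(x-1)}\,\frac{P(x+K-1)}{P(x+K)}\,\frac{[1]^2[y-K][y+K]}{[K+1]^2[y]^2}\\
&\le\frac{[y-K][y+K]}{[y]^2}\cdot\frac{[y-K'][y+K']}{[y-1][y+1]}.
\end{align*}
The last step is an equality, except for $i=1$ in types $B$, $D$ and $i=r-1$ in type $D$. There, a removable singularity produces an extra factor $1/2$.

The second fraction is at most $1$, since $K'\ge1$ and $\log[z]$ is concave. The functions $\log([z]/z)$ and $\log([z]/(\ell-z))$ are concave on $(0,\ell)$ too, and $1\le\min(y-K,\ell-y-K)\le3e(i)$. Therefore
\[
2H_i-H_{i-1}-H_{i+1}\ge b_{e(i)},\qquad b_j:=\log\Big(1+\frac{K^2}{3j(3j+2K)}\Big).
\]
The Green function of the second difference is $\min(i,j)(r-\max(i,j))/r$, and $H_0,H_r\ge0$. It follows that
\[
H_i\ge\frac12\sum_{1\le j\le r/2}\min(e(i),j)\,b_j.
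\]
Fix an integer $M$, and let $r,K\ge3M$. The terms with $j\le M$ give $H_i\ge\frac M2\log\frac K{9M}$. For $j\ge M$ we have $b_j\ge M^2/(30j^2)$, which gives $H_i\ge\frac{M^2}{60}\log\frac{e(i)}M$. Since $M$ is arbitrary, the lemma follows.
\end{proof}

Let $n(c)$ be the number of nonzero affine labels of $c$. The next result is a quantum analog of the bounds of \cite{GLM} for compact groups of large rank.

\begin{proposition}\label{zeta}
As $\min(r,k)\to\infty$, we have $\min_{c\notin\J}d_c\to\infty$, and for all $\eps,N>0$,
\[
\frac1{|\J|}\sum_{c\in P_k\setminus\J}n(c)^Nd_c^{-\eps}\longrightarrow0.
\]
\end{proposition}

\begin{proof}
We show that, up to $|\J|$ choices, a color $c\notin\J$ can be described by $o(H(c))$ bits.

We start with a lower bound for $H$. By the product formula for the sine, $H$ is, up to constants, the sum of the logarithms of the values of $c+\rho$ on the positive real affine coroots. Each term is concave, so it contributes a non-negative amount to $H(c)-\sum p_iH(v_i)$. If $I$ is a proper connected set of $n$ nodes, the sum of its simple coroots is such a coroot. Its contribution is
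\[
G_I=\log\Big(1+\frac1n\sum_{i\in I}a_i\Big)-\sum_{i\in I}p_i\log\Big(1+\frac k{m_in}\Big).
\]
Call $p=\sum_{i\in I}p_i$ the mass of $I$, and call $I$ \emph{light} if $p\le1/2$. If $I$ is light and $p>0$, define $t$ by $pt=\frac1n\sum_Ia_i$. Then $t\ge k/(2n)$, and by concavity,
\[
G_I\ge\log(1+pt)-p\log(1+t)=\int_0^t\frac{p}{1+pu}\,\frac{(1-p)u}{1+u}\,du.
\]
On the range $u\ge\min(1,t)/2$, the second factor is at least $\min(1,t)/6$. That range carries at least $2/5$ of the integral of the first factor. Hence $G_I\ge\frac1{15}\min(1,t)\log(1+pt)$. We also have $\log(1+pt)\ge\frac1n\sum_I\log(1+a_i)$. Let $N_i(n)$ be the number of light connected sets of size $n$ containing $i$. Summing over $I$, we get at every point of the simplex
\begin{equation}\label{low}
H(c)\ge\sum_ip_iH(v_i)+\frac1{30}\sum_i\log(1+a_i)\sum_n\frac{N_i(n)}n\min\Big(1,\frac kn\Big).
\end{equation}
All terms are non-negative, by Lemma~\ref{vertex}.

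Next we estimate the sizes of the labels. Suppose first that $p_z>1/2$ for a special node $z$. The complement of $z$ is connected and light, so $N_i(n)\ge1$ for $i\ne z$ and $n\le r$. By \eqref{low},
\begin{equation}\label{labels}
\sum_{i\ne z}\log(1+a_i)=o(H).
\end{equation}
The left side is at least $\log2$, because $c\notin\J$.

Suppose now that $p_z\le1/2$ for all special $z$. We claim that $\log k=o(H)$. By concavity, it is enough to check this at the vertices of the polytope defined by these inequalities. At such a vertex, either a non-special node has mass at least $1/2$, or two special nodes have mass $1/2$ each. Lemma~\ref{vertex} covers the first case. In the second, the proof of \eqref{labels} applies, and its left side is $\log(1+k/2)$. This proves the claim.

Fix $M\ge2$. The connected sets of size at most $M$ which are not light meet each other, so they cover $O(M)$ nodes. By the claim, these nodes contribute $o(H)$ to $\sum\log(1+a_i)$. All other nodes have $N_i(n)\ge1$ for $n\le M$, and by \eqref{low} they contribute at most $30H/\log M$. Hence $\sum_i\log(1+a_i)=o(H)$, and \eqref{labels} holds for any $z$. In both cases, $H\to\infty$ and $n(c)=o(H)$.

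We turn to the positions of the nonzero labels. Let $S=\{i:a_i>0\}$. For $i\in S$, let $R_i$ be the least radius of a ball about $i$, in the graph distance, which has mass greater than $1/2$. Choose $z\in S$ with $R_z$ minimal; this agrees with the choice of $z$ in the first case above. Any two of these balls meet, so $\dist(i,z)\le2R_i$.

Set $D_i=\min(R_i,e(i))$. For $n<D_i$, there are $n$ intervals of size $n$ containing $i$, and all are light. If $k\ge M$, then \eqref{low} gives $H\ge\frac{\log2}{30}M\sum_S\log^+(D_i/M)$. Since $|S|=o(H)$ and $M$ is arbitrary,
\begin{equation}\label{pos}
\sum_{i\in S}\log(2+D_i)=o(H).
\end{equation}
In types $B$, $C$, $D$, we also have $\log(2+e(z))=o(H)$. This follows from \eqref{pos} if $R_z\ge e(z)/2$ or $e(z)<4$. Otherwise, half of the mass lies on non-special nodes with $e(i)\ge e(z)/2$, and it follows from \eqref{low} and Lemma~\ref{vertex}.

The color $c$ is determined by $z$ and the pairs $(i,a_i)$, $i\in S\setminus\{z\}$, because the level determines $a_z$. Each such $i$ is within distance $2D_i$ of one of the nodes $z$, $0$, $r$. At most four nodes lie at a given distance from a given node. So the pair can be written as a self-delimiting binary string of length $O(\log(1+a_i)+\log(2+D_i))$. By \eqref{labels} and \eqref{pos}, the total length is $o(H)$. In types $B$, $C$, $D$, the node $z$ takes $o(H)$ further bits. In type $A$, there are $r+1=|\J|$ choices for it.

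Consequently, for large $\min(r,k)$ and all $t$, at most $2|\J|e^{\eps t/2}$ colors outside $\J$ have $H\le t$. Since $n(c)\le H(c)$ and $\min_{c\notin\J}H\to\infty$, summing over the ranges $t\le H<t+1$ completes the proof.
\end{proof}

\section{Main results}

Let $G$ be the compact simply connected group associated to $\g$. Define $\mu:G^{2g}\to G$ by $\mu(x)=[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$, so that $\mu^{-1}(1)=\Hom(\pi_1\Sigma,G)$. Let $\Omega\subset G^{2g}$ be the set where the commutator map is a submersion at $(x_1,x_2)$. Then $\mu$ is a submersion on $\Omega$. The quotient of the Haar volumes is therefore a smooth positive measure on the analytic manifold $\mathcal R=\Omega\cap\mu^{-1}(1)$. We will see that it is finite, and we denote its normalization by $\nu$. It projects to the normalized symplectic volume of the moduli space \cite{Wi,S}, but we do not need this.

\begin{theorem}\label{fixed}
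Fix $\g$ and a link $L\subset\Sigma\times[0,1]$ with components $L_j$ colored by dominant weights $\lambda_j$. Set $f_L(x)=\prod_j\ch_{\lambda_j}(x(L_j))$, where $\ch_\lambda$ is the character of $V_\lambda$. Then
\[
\lim_{k\to\infty}\tau(T_L)=\int_{\mathcal R}f_L\,d\nu.
\]
\end{theorem}

\begin{proof}
The number of states with $c_{R_0}=c$ is bounded independently of $c$ and $k$, since $c\otimes\lambda$ has at most $\dim V_\lambda$ summands. The heights of adjacent regions differ by at most $\max\log\dim V_{\lambda_j}$. Since $\sum\sigma_R=2g-2$, Lemma~\ref{sum} gives $|t_c(L)|\le Cd_c^{2-2g}$.

Fix $c$, write $\Sigma^\circ$ as a disc with $2g$ bands, and compute $t_c(L)$ by rule (b). The result is a fixed contraction of $R$-matrices, duality maps and projections onto invariants. For large $k$, all highest weights which occur lie in $P_k$. These maps are then specializations of the ones for generic $q$, which are regular at $q=1$. At $q=1$, the braiding is the flip and the projection on a band is the average over $G$. Hence
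\[
t_c(L)\longrightarrow\dim V_c\int_{G^{2g}}f_L(x)\ch_c(\mu(x))\,dx,
\]
where $f_L$ is extended to $G^{2g}=\Hom(\pi_1\Sigma^\circ,G)$ by the same formula.

By Lemma~\ref{tight} and the invariance under $\J$, the quantity $|\J|^{-1}\sum t_c(L)$ tends to the sum of these limits over all dominant weights. That sum converges absolutely. It therefore equals
\begin{equation}\label{heat}
\lim_{s\to0}\int_{G^{2g}}f_L(x)\,Q_s(\mu(x))\,dx,
\end{equation}
where $Q_s$ is the heat kernel of $G$.

On compact subsets of $\Omega$, the measures $Q_s(\mu)\,dx$ converge to the quotient measure on $\mathcal R$. It remains to see that no mass accumulates near the complement of $\Omega$. The commutator map pushes Haar measure to the density $\Phi=\sum\ch_c/\dim V_c$, which belongs to $L^2(G)$. By Sard's theorem, its critical set is thus a closed null set. If $0\le\omega\le1$ is a function on $G^2$, the image of $\omega\,dx_1dx_2$ has a density $0\le\Phi_\omega\le\Phi$, and
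\[
\int\omega(x_1,x_2)\,Q_s(\mu(x))\,dx\le\|\Phi_\omega*\Phi^{*(g-1)}\|_\infty\le\|\Phi_\omega\|_2\|\Phi\|_2.
\]
The right side tends to $0$ with $\int\omega$, by dominated convergence. Taking $\omega=1$ near the critical set shows that \eqref{heat} is the integral of $f_L$ against the quotient measure. The case $L=\emptyset$ shows that its mass is $\sum(\dim V_c)^{2-2g}$, and the theorem follows from \eqref{tau}.
\end{proof}

For classical $\g$, let $V$ be the defining representation. Set $X=V\oplus V^*$ in type $A$, and $X=V$ otherwise. Let $M_a$ be the $a$th moment of the centered Gaussian with variance $2$ in type $A$, and $1$ otherwise.

\begin{theorem}\label{large}
Let $\alpha$, $\beta$ be non-isotopic essential simple closed curves. If $\g$ runs through one classical series and $\min(r,k)\to\infty$, then for all integers $a,b\ge0$,
\[
\tau\big((T^X_\alpha)^a(T^X_\beta)^b\big)\longrightarrow M_aM_b.
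\]
\end{theorem}

\begin{proof}
For $r,k>a$, the object $X^{\otimes a}$ decomposes as the classical module does. By classical invariant theory, the number of its summands stays bounded, and exactly $M_a$ of them are trivial, as in \cite{DS}. No other summand $\lambda$ lies in $\J$, since $(\lambda,\theta)\le a<k$. So it is enough to prove that $\tau(T_\alpha^\lambda T_\beta^{\lambda'})\to0$ for simple $\lambda\subset X^{\otimes a}$ and $\lambda'\subset X^{\otimes b}$, not both trivial.

Put the curves in minimal position. Given a state, let $c$ be a color of largest dimension in it. By Lemma~\ref{coerc}, $e^{-E(h)}\le d_c^{-\eps}$. Looking at one edge of each curve, we get $d_c^2\ge\max(d_\lambda,d_{\lambda'})$. This exceeds $1$ by Proposition~\ref{zeta}, so $c\notin\J$.

We now count the states in which a given region has color $c$. A nonzero weight of $X$ changes at most three affine labels and lowers at least one. Each label is lowered by at most two weights of $X$. Hence $c\otimes X$ has at most $2n(c)+1$ summands $c'$, and each has $n(c')\le n(c)+3$. Go through the edges in such an order that one side of each is already colored. At each edge, the other color and the basis vector can be chosen in a number of ways bounded by a polynomial in $n(c)$. So there are at most $Cn(c)^N$ such states, where $C$, $N$ depend only on $a$, $b$ and the curves.

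The denominator in \eqref{tau} is at least $|\J|$. Thus
\[
|\tau(T_\alpha^\lambda T_\beta^{\lambda'})|\le\frac{C'}{|\J|}\sum_{c\notin\J}n(c)^Nd_c^{-\eps},
\]
and this tends to $0$ by Proposition~\ref{zeta}.
\end{proof}

\begin{theorem}\label{main}
Let $\phi\in\Mod(\Sigma)$ be non-central and let $\eta>0$. Then there is $k_0=k_0(\phi,\eta)$ such that $\Theta_{\g,k}(\phi)<\eta$ for all $k\ge k_0$ and all complex simple Lie algebras $\g$.
\end{theorem}

\begin{proof}
Dehn twists generate $\Mod(\Sigma)$, so there is an essential simple closed curve $\alpha$ which is not isotopic to $\beta=\phi(\alpha)$ as an unoriented curve. Suppose that $\Theta_{\g,k}(\phi)\ge\eta$ along a sequence with $k\to\infty$. After passing to a subsequence, either $\g$ is constant, or it runs through one classical series with $r\to\infty$. In the first case let $X$ be the adjoint representation, and in the second let $X$ be as in Theorem~\ref{large}.

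By \eqref{cov}, Lemma~\ref{sep} applies to $A=T^X_\alpha$ and $B=T^X_\beta$. Its measures $m$ give mass at least $\eta^2$ to the diagonal. The diagonal is closed, so the same is true for any weak limit.

If $r\to\infty$, then by Theorem~\ref{large} and the method of moments, $m$ converges to a product of two Gaussians. This is a contradiction.

If $\g$ is constant, then by Theorem~\ref{fixed}, $m$ converges to the law of the pair $\big(\ch_\theta(x(\alpha)),\ch_\theta(x(\beta))\big)$ under $\nu$. The analytic function
\[
f(x)=\ch_\theta(x(\alpha))-\ch_\theta(x(\beta))
\]
thus vanishes on a set of positive measure, and hence on an open subset of $\mathcal R$. That subset is a maximal totally real submanifold of the smooth part of $\Hom(\pi_1\Sigma,G_{\mathbf C})$. By a theorem of Li \cite{L}, this variety is irreducible when $g\ge2$ and $G_{\mathbf C}$ is semisimple and simply connected. So $f$ vanishes on all of it.

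By pinching $\alpha$, choose a hyperbolic metric in which $\alpha$ is shorter than $\beta$. Lift its holonomy to $SL_2(\mathbf R)$, and compose with the homomorphism $SL_2(\mathbf C)\to G_{\mathbf C}$ of the root $\theta$. On a geodesic of length $l$, the adjoint character takes the value $r+2\sum_{\xi>0}\cosh((\xi,\theta)l/2)$, which is strictly increasing in $l>0$. Hence $f\ne0$ at this point, again a contradiction.
\end{proof}

The hypothesis of large level cannot be replaced by that of large rank. For $\mathfrak{sl}_n$ at level one, all colors are invertible, and separating Dehn twists act by scalars for every $n$. We do not determine here the limit of $\Theta_{\g,k}$ at a fixed level as the rank grows.

\section{Distances and eigenvalues}\label{sec5}

Theorem~\ref{main} says that operators of distinct classes become orthogonal. This gives a gap in the operator norm which does not depend on the classes or on $\g$.

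\begin{corollary}
Let $\phi_1,\dots,\phi_n$ be distinct modulo the center of $\Mod(\Sigma)$, and let $\delta<\sqrt2$. There is $k_0$ such that for all $k\ge k_0$ and all $\g$, the operators $U(\phi_i)$ are linearly independent, and
\[
\|U(\phi_i)-zU(\phi_j)\|>\delta\qquad\text{for } i\ne j,\ |z|=1.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, the Gram matrix $\tau(U(\phi_i)^*U(\phi_j))$ tends to the identity, uniformly in $\g$. It remains to use $\|W\|^2\ge\tau(W^*W)$.
\end{proof}

In particular, each non-central class is detected above one and the same level by the theories of all simple Lie algebras. For classes of infinite order, we can describe the whole spectrum.

\begin{corollary}
Let $\phi$ have infinite order. Along any sequence $(\g,k)$ with $k\to\infty$, and for any choice of unitary representatives, the eigenvalues of $U(\phi)$ equidistribute on the unit circle. In particular, $\min_{|z|=1}\|U(\phi)-z\|\to2$.
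\end{corollary}

\begin{proof}
The center of $\Mod(\Sigma)$ is finite, so $\phi^n$ is non-central for $n\ne0$. Then $|\tau(U(\phi)^n)|=\Theta_{\g,k}(\phi^n)\to0$, and Weyl's criterion applies.
\end{proof}

\end{document}
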